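\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\def\C{\mathbb C}\def\P{\mathbb P}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cE{\mathcal E}
\def\bP{\overline{\mathcal P}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\age}{age}\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The Kodaira dimension of odd minimal strata of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every genus, the Kodaira dimension of the moduli space of non-hyperelliptic pointed curves $(C,p)$ for which $(g-1)p$ is an odd theta characteristic. It is uniruled for $g\le 11$, and of general type for $g\ge 12$. We also show that every component of every stratum of holomorphic differentials of genus at most $11$ is uniruled.

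This fills the gap between results of Barros and Bud in low genus and of Chen, Costantini and M\"oller in high genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Farkas and Verra proved that the moduli space of odd spin curves is uniruled up to genus $11$ and of general type from genus $12$ on \cite{FV}. This space is stratified by the multiplicities of the zeros of the theta characteristic. The deepest stratum has codimension $g-2$, so results about general curves say little about it. Here we show that it changes its birational type in the same genus.

We work over $\C$. For a partition $\mu=(m_1,\dots,m_n)$ of $2g-2$ into positive parts, the stratum $\cP_g(\mu)\subset\mathcal M_{g,n}$ consists of the pointed curves with $K_C\sim\sum m_ip_i$. Its components were classified in \cite{KZ}. For $g\ge3$, the minimal stratum $\cP_g(2g-2)$ has a unique non-hyperelliptic component on which $h^0((g-1)p)$ is odd. We denote it by $\cP_g^-$; it has dimension $2g-1$. Birational properties always refer to coarse moduli spaces.

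\begin{Thm}\label{main}
The space $\cP_g^-$ is uniruled for $g\le11$, and of general type for $g\ge12$.
\end{Thm}

The range $g\ge13$ is a theorem of Chen, Costantini and M\"oller \cite{CCM}, which we quote. We prove the remaining cases, and most of the work goes into genus $12$. In low genus the result holds for all strata.

\begin{Thm}\label{main2}
For $2\le g\le 11$, every component of every stratum $\cP_g(\mu)$ is uniruled.
\end{Thm}

By Theorem \ref{main}, the bound on the genus is sharp.

\subsection{Comparison with earlier work}
Barros proved Theorem \ref{main2} for $g\le8$, and for partitions with many parts when $9\le g\le11$ \cite{Bar}. Bud completed the case $g=9$ \cite{Bud}. For $\cP_g^-$ the picture is as follows.
\begin{center}
\begin{tabular}{|l||c|c|c|c|c|}\hline
genus & $\le8$ & $9$ & $10,\ 11$ & $12$ & $\ge13$\\\hline\hline
type & uniruled & uniruled & uniruled & general & general\\\hline
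source & \cite{Bar} & \cite{Bud} & Thm.~\ref{main} & Thm.~\ref{main} & \cite{CCM}\\\hline
\end{tabular}
\end{center}

\subsection{Proof strategy}
As in \cite{FV,Bar}, our rational curves are pencils of hyperplane sections of a surface, with a singular curve of genus $11$ standing in when $g=10$. We do not need the surface to be a K3 surface. Any surface other than a cone will do, and one exists by semicontinuity.

In genus $12$, the canonical bundle is $12\psi$, up to the boundary and a Weierstrass divisor of the kind used in \cite{CCM}. Only two families of boundary divisors cause trouble. Along them, the marked point lies on a rational or an elliptic component. We construct sections of powers of $\psi$ from the Laurent expansions of spinors at $p$, chosen to vanish for curves of genus $0$ and $1$. This gives a canonical form, so $\cP_{12}^-$ is not uniruled. The pencil construction then forces the Wahl map of its general member to be surjective. That in turn yields enough pluricanonical forms.

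\subsection{Related questions}
We do not decide whether $\cP_g^-$ is rationally connected for $g=9,10,11$. Nor do we treat the other strata of genus $12$.

\section{Background: multi-scale differentials, canonical curves}

\subsection{Review: the boundary}\label{bdry}
Write $\cP=\cP^-_{12}$. We recall the compactification of \cite{BCGGM}; see also \cite{CMZ}. It is a smooth proper Deligne--Mumford stack $\bP$ with normal crossing boundary $D$, and it maps to $\overline{\mathcal M}_{12,1}$.

A point of $\bP$ determines a stable pointed curve $(X,p)$ whose components are arranged in levels. Each component carries a non-zero meromorphic differential, given up to one scalar per level. These have order $22$ at $p$, and no other zeros or poles away from the nodes. At a \emph{horizontal} node, both branches have simple poles, with opposite residues. At a \emph{vertical} node $e$, the orders are $\kappa_e-1$ on the upper branch and $-\kappa_e-1$ on the lower one, where $\kappa_e\ge1$. For each level $j$, and each connected component of the part of $X$ above it, the residues at the nodes joining that component to level $j$ sum to zero. Conversely, all such data occur in the boundary of the minimal stratum.

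We call $p$ and the upper branches of the vertical nodes the \emph{zeros}. By stability, every component contains a zero. In particular, the lowest level is irreducible and contains $p$.

The boundary consists of the horizontal divisor $D_h$ and of prime divisors $D_\Gamma$. At a general point of $D_\Gamma$, the curve is the union of a smooth lower curve $X_\Gamma\ni p$ of genus $g_\Gamma$ and a smooth upper curve $Y$ with $n_\Gamma$ components. The nodes identify $x_e\in X_\Gamma$ with $q_e\in Y$. We call $(\kappa_e)$ the \emph{type} of $D_\Gamma$; it satisfies
\begin{equation}\label{degree}
\textstyle\sum_e(\kappa_e+1)=24-2g_\Gamma .
\end{equation}
Put $\ell=\operatorname{lcm}(\kappa_e)$ and $l_e=\ell/\kappa_e$. If $t$ is an equation of $D_\Gamma$, then the node $e$ has smoothing parameter $t^{l_e}$. The differential, scaled to be finite and non-zero on $X_\Gamma$, has a pole of order $\ell$ along $Y$.

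If all $\kappa_e$ are odd, the limit spin structure consists of
\[
\textstyle\vartheta_Y=\cO_Y\bigl(\sum\frac{\kappa_e-1}2q_e\bigr)\quad\text{and}\quad
\vartheta_\Gamma=\cO_{X_\Gamma}\bigl(11p-\sum\frac{\kappa_e+1}2x_e\bigr).
\]
Since parity is constant in families of stable spin curves \cite{Cor},
\begin{equation}\label{parity}
h^0(\vartheta_Y)+h^0(\vartheta_\Gamma)\ \text{ is odd.}
\end{equation}

At an arbitrary point of $\bP$ there are three kinds of local coordinates:
\begin{itemize}
\item an equation $t_i$ of a divisor $D_{\Gamma_i}$, for each passage between consecutive levels;
\item the smoothing parameters of the horizontal nodes;
\item for each level $j$, coordinates on $\P(H_j)$ at the class of the differential.
\end{itemize}
Here $H_j\subset H^1(\widetilde X_j\setminus\text{poles},\text{zeros};\C)$ is cut out by the residue conditions, where $\widetilde X_j$ is the normalisation of level $j$. It is defined over $\Q$. A vertical node has smoothing parameter $\prod t_i^{\ell_i/\kappa_e}$, taken over the passages that it crosses.

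\begin{Lem}\label{rep}
Let $G$ be the dual graph of $X$. As representations of the stabiliser of the point, $\bigoplus H_j$ contains $H^1(X)=H^1(\widetilde X)\oplus H_1(G)$, and
\[
\textstyle\bigoplus H_j\oplus\C^{\mathrm{hor}}\cong H^1(\widetilde X)\oplus H_1(G)^{\oplus2},
\]
where $\C^{\mathrm{hor}}$ is spanned by the oriented horizontal edges.
\end{Lem}
\begin{proof}
The space $H_j$ has a filtration with three quotients: the functions on the zeros modulo the functions on the components, the group $H^1(\widetilde X_j)$, and the admissible residues. The last is $H_1(G_{\ge j})/H_1(G_{>j})$, so these add up to $H_1(G)$. By Euler's formula, the first quotients together with $\C^{\mathrm{hor}}$ also add up to $H_1(G)$.
\end{proof}

\subsection{Extensions of canonical curves}
Let $X\subset H=\P^{h-1}$ be a canonical curve of arithmetic genus $h$. We call it \emph{extendable} if $X=S\cap H$ for an integral surface $S\subset\P^h$ that is not a cone over $X$.

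\begin{Thm}\label{known}
\begin{enumerate}
\item[(a)] \cite{MM,Muk} For $3\le h\le9$ and $h=11$, the general canonical curve is a hyperplane section of a smooth K3 surface.
\item[(b)] \cite{Wah,ABS} A smooth curve of genus at least $11$ and Clifford index at least $3$ is extendable if its Wahl map $\bigwedge^2H^0(K)\to H^0(3K)$ is not surjective.
\item[(c)] \cite{Bul,Bud} The general $(C,p)\in\cP$ has $h^0(11p)=1$ and gonality $7$.
\end{enumerate}
\end{Thm}
The Clifford index is at least the gonality minus $3$ \cite{CM}, so (b) applies to the curves in (c).

\section{Pencils of hyperplane sections}

The first lemma uses Pinkham's degeneration of a surface to the cone over its hyperplane section \cite{Pin}.

\begin{Lem}\label{extend}
Let $X$ be an integral canonical curve with at most nodes and cusps, of arithmetic genus $3\le h\le9$ or $h=11$. Then $X$ is extendable.
\end{Lem}
\begin{proof}
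Deform $X=X_0$ inside $H$ to curves $X_t$ as in Theorem \ref{known}(a). All of them, including $X_0$, are projectively normal \cite{Sch}. So the cones $CX_t$ with a fixed vertex form a flat family. Consider the scheme of pairs $(S,t)$ with $S\in\operatorname{Hilb}(\P^h)$ and $S\supset X_t$.

The group fixing $H$ pointwise has dimension $h+1$. For general $t$, a K3 surface extending $X_t$ has finite stabiliser, and its orbit closure contains $CX_t$. Thus the fibre over $t$ has dimension at least $h+1$ at $CX_t$. By semicontinuity, the same holds for $t=0$.

The cones over $X$ depend on $h$ parameters. Hence there are surfaces $S\supset X$ arbitrarily close to $CX$ that are not cones. They are integral, and $S\cap H=X$ because the Hilbert polynomials agree.
\end{proof}

Let $(C,p_1,\dots,p_n)$ be general in a non-hyperelliptic component of a stratum, with differential $\omega$. Then $C$ is not hyperelliptic. Also, $(C,\dv\omega)$ has no automorphisms. Indeed, an automorphism would act trivially on the period chart $\P H^1(C,\{p_i\})$, and hence as $\pm1$ on $H^1(C)$.

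Let $X$ be either $C$, or a curve with normalisation $C$ and a single node or cusp $o$. Suppose that its canonical model is extendable to a surface $S$. Let $u$ be an equation of $H$, and let $u'$ be a linear form restricting to $\omega\in H^0(\omega_X)$. Put
\[
X_s=S\cap\{u=su'\}.
\]
For small $s$, this is an integral non-degenerate curve of genus $h$ and degree $2h-2$, so it is canonical. On it, $u'$ cuts out the base scheme of the pencil. Thus $u'$ defines a differential $\omega_s$ on the normalisation $C_s$.

\begin{Lem}\label{noniso}
The pairs $(C_s,\dv\omega_s)$, for general $s$, are not all isomorphic to $(C,\dv\omega)$.
\end{Lem}
\begin{proof}
Suppose that they are. The isomorphisms are unique, so they give a birational map $C\times\P^1\dashrightarrow S$ taking $C\times\{s\}$ to $X_s$. Let $\widetilde S\to S$ be a resolution that is an isomorphism over the smooth locus. This locus contains $X\setminus\{o\}$. We obtain a morphism $\widetilde S\to C$.

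A general pencil of hyperplane sections containing $X$ gives a fibration of genus at most $h$. If $X$ is singular, one fibre contains $C$, of genus $h-1$, and all curves lying over $o$. So the latter have geometric genus at most one, and $\widetilde S\to C$ contracts them. Hence, in either case, the general fibre of $\widetilde S\to C$ avoids the base points of the pencil $X_s$. It meets $X_s$ once, so it maps to a line.

These lines define a rank two bundle $\cE$ on $C$, of degree $2h-2$. No line of $S$ lies in $H$. Therefore $u$ gives an exact sequence
\[
0\to\cO_C\to\cE\to K_C(\Sigma)\to0,
\]
where $\Sigma$ is the conductor of $X$, and all sections of $K_C(\Sigma)$ lift. The extension class therefore annihilates the image of
\[
H^0(K_C)\otimes H^0(K_C(\Sigma))\to H^0(K_C^2(\Sigma)).
\]
This image contains $H^0(K_C^2)$ by Noether's theorem. It surjects onto the restriction to $\Sigma$, since $K_C$ is very ample and $K_C(\Sigma)$ has no base points. So the sequence splits. The quotient $\cE\to\cO_C$ defines a point common to all the lines, and $S$ is a cone, a contradiction.
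\end{proof}

\begin{Prop}\label{pencil}
A non-hyperelliptic component of a stratum is uniruled if its general curve is extendable. Moreover, every non-hyperelliptic component of $\cP_{10}(18)$ is uniruled.
\end{Prop}
\begin{proof}
If $X=C$, then $X_s$ is smooth for general $s$, and $\dv\omega_s=\sum m_ip_i$. By Lemma \ref{noniso}, the pencil gives a non-constant rational curve through the general point of the component.

For the second claim, let $X$ have a cusp at the marked point. It is extendable by Lemma \ref{extend}. Near the cusp $f(x,y)=0$, the surface has an equation $f+uk=0$. We can write $u'=\phi(x,y)+uk'$, with $\phi\in(x,y)^{10}$. Eliminating $u$ gives a local equation
\begin{equation}\label{local}
f+s\phi k_s=0
\end{equation}
for $X_s$, with $k_s$ holomorphic. So $X_s$ still has a cusp at $o$, and this is the only zero of $u'$ on $X_s$. Hence $(C_s,\omega_s)$ stays in the stratum, and we conclude as before.
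\end{proof}

\section{Main proof}

From now on $g=12$. Our aim in this section is Theorem \ref{technical}, which turns sections of a line bundle $\cL$ on $\bP$ into pluricanonical forms.

\subsection{The canonical bundle}
Let $\psi$ be the cotangent line at $p$, and let $\lambda$ be the determinant of the Hodge bundle. Over a chart of $\bP$, choose a coordinate $z$ at $p$, and normalise $\omega=(z^{22}+\cdots)\,dz$.

Consider the matrix of Taylor coefficients at $p$ of a basis of the Hodge bundle. Let $W$ be its maximal minor for $z^0,\dots,z^{10},z^{22}$. As $\omega$ has order $22$, this defines a section of $\psi^{89}\otimes\lambda^{-1}$. On $\cP$, it is non-zero exactly where $h^0(11p)=1$.

Let $\varepsilon_e=1$ if $\kappa_e$ is odd, and $\varepsilon_e=0$ otherwise. Put
\[
p_\Gamma=\ell n_\Gamma+\sum_e l_e\,\frac{\kappa_e^2-\varepsilon_e}8 .
\]

\begin{Lem}\label{minors}
Every maximal minor vanishes along $D_\Gamma$ to order at least $p_\Gamma$. If all $\kappa_e$ are odd, the order is at least $p_\Gamma+h^0(\vartheta_Y)-n_\Gamma$.
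\end{Lem}
\begin{proof}
Restrict the universal curve $\pi$ to a general transversal disc. The sections of $\omega_\pi(\ell Y)$ are regular at $p$. So every minor is divisible by $t^d$, where $d$ is the length of $\pi_*\omega_\pi(\ell Y)/\pi_*\omega_\pi$. Since $R^1\pi_*\omega_\pi$ is torsion-free, $d=h^0(\omega_\pi(\ell Y)/\omega_\pi)$.

Let $I_j$ be the ideal of functions of order at least $j$ along $Y$, and put $s=\lceil\ell/2\rceil$. The polar parts of order at most $s$ form a space dual to $H^1(\cO/I_s)$. The polar parts of $t^j\omega$ along the single components of $Y$, for $0\le j<\ell-s$, are independent modulo this space. Therefore
\[
d\ge(\ell-s)n_\Gamma+h^0(\cO/I_s)-\chi(\cO/I_s).
\]
The powers of $t$ show that $h^0(\cO/I_s)\ge(s-1)n_\Gamma+h^0(I_{s-1}/I_s)$. We have $I_j/I_{j+1}\cong\cO_Y(\sum\lfloor j/l_e\rfloor q_e)$. So the last term is at least $n_\Gamma$, and it equals $h^0(\vartheta_Y)$ if all $\kappa_e$ are odd. Finally,
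\[
-\chi(\cO/I_s)=\sum_e\sum_{0\le j<s}\Bigl(\frac{\kappa_e-1}2-\Bigl\lfloor\frac j{l_e}\Bigr\rfloor\Bigr)=\sum_el_e\,\frac{\kappa_e^2-\varepsilon_e}8.\qedhere
\]
\end{proof}

Thus $W$ defines a section $W'$ of $\cN=\psi^{89}\otimes\lambda^{-1}(-\sum p_\Gamma D_\Gamma)$. Put
\begin{equation}\label{c}
c_\Gamma=\ell\Bigl(11n_\Gamma-12+g_\Gamma+\sum_{\kappa_e\text{ odd}}\Bigl(\frac12-\frac1{2\kappa_e}\Bigr)+\sum_{\kappa_e\text{ even}}\Bigl(\frac12+\frac1{\kappa_e}\Bigr)\Bigr).
\end{equation}
The next statement combines known formulas for $K_{\bP}$ and $\lambda$ \cite{CMZ,KoZ,CCM}. We need it integrally, so we give the argument.

\begin{Prop}\label{canonical}
There is a non-zero map $\psi^{12}\otimes\cN^{12}(D_h+\sum c_\Gamma D_\Gamma)\to K_{\bP}(D)$.
\end{Prop}
\begin{proof}
Let $\Pi_1,\dots,\Pi_{24}$ be the periods of $\omega$ in a symplectic basis. The form
\[
\Theta=\sum(-1)^i\Pi_i\,d\Pi_1\wedge\dots\wedge\widehat{d\Pi_i}\wedge\dots\wedge d\Pi_{24}
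\]
is single-valued and has degree $24$ in $\omega$. So it identifies $\psi^{552}$ with $K_\cP$.

Near $D_h$, all periods are $O(\lvert\log t\rvert)$. Near $D_\Gamma$, they are $O(|t|^{-\ell}\lvert\log t\rvert)$, and they are bounded on the cycles in the lower subsurface. By \eqref{degree}, those cycles span a subspace of codimension $N_\Gamma=n_\Gamma+\sum\kappa_e$. Logarithmic derivatives satisfy the same bounds. Hence $\Theta$ extends to a map
\[
\textstyle\psi^{552}\to K_{\bP}\bigl(D+\sum\ell N_\Gamma D_\Gamma\bigr).
\]

Outside codimension two, we have $\omega_\pi\cong\pi^*\psi^{23}(22p-\sum\ell Y)$. Its Deligne pairing with itself is $\psi^{528}(-\sum_\Gamma\ell\sum_e\kappa_eD_\Gamma)$. Mumford's isomorphism then gives
\[
\textstyle\lambda^{12}\cong\psi^{528}\bigl(D_h+\sum_\Gamma\ell\sum_e(\kappa_e^{-1}-\kappa_e)D_\Gamma\bigr).
\]
Since $552=12+12\cdot89-528$, we obtain the required map, with coefficients $12p_\Gamma+\ell\sum(\kappa_e^{-1}-\kappa_e)-\ell N_\Gamma$. By \eqref{degree}, these equal $c_\Gamma$.
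\end{proof}

We call $D_\Gamma$ \emph{elliptic} if $n_\Gamma=g_\Gamma=1$ and all $\kappa_e=1$. We call it \emph{rational} if $n_\Gamma=1$, $g_\Gamma=0$ and all $\kappa_e$ are odd. In the rational case there are at least two nodes. We number them so that $l_1\le l_2\le\cdots$, and put $m=(l_1+l_2)/2$.

\begin{Lem}\label{numerics}
\begin{enumerate}
\item[(a)] If $D_\Gamma$ is elliptic, then $c_\Gamma=0$. If it is neither elliptic nor rational, then $c_\Gamma>0$. If some $\kappa_e$ is even, then $c_\Gamma\ge l_e$.
\item[(b)] If $D_\Gamma$ is rational, then $c_\Gamma\ge-\min(m,11)$. Moreover $m<10l_1$, except for the types $(19,1,1)$ and $(21,1)$, where $l_1=1$ and $m=10$ and $11$, respectively.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{degree}, the number of even $\kappa_e$ is even. So (a) follows from \eqref{c}, as does $c_\Gamma\ge-m$ in (b). If three of the $\kappa_e$ exceed $1$, then $c_\Gamma\ge0$. Otherwise $\ell$ divides $\kappa_1\kappa_2$, and $2m\le\kappa_1+\kappa_2\le22$. The last claim follows from $l_2/l_1=\kappa_1/\kappa_2$.
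\end{proof}

\subsection{Invariants of spinors}
Let $(C,p)\in\cP$ satisfy $W\ne0$. Put $\vartheta=\cO(11p)$ and $x=1/z$. For $0\le i\le10$ there is a section
\[
s_i=\Bigl(x^i+\sum_{j=0}^{10}a_{ij}x^{-j-1}+O(x^{-12})\Bigr)\sqrt{dx}
\]
of $\vartheta(11p)$, unique up to adding multiples of $\sqrt\omega$. Since $\Res_p s_is_j=0$, the matrix $(a_{ij})$ is skew. Its entries play the role of the Taylor coefficients of the Szeg\H{o} kernel \cite{Fay}.

Under rescaling of $z$, the entry $a_{ij}$ transforms as a section of $\psi^{i+j+1}$. We call $i+j+1$ its \emph{weight}. The first eleven Taylor coefficients of the differential $s_i\sqrt\omega$ are holomorphic on a chart of $\bP$. So Cramer's rule gives:
\begin{equation}\label{cramer}
Wa_{ij}\text{ is a combination of maximal minors with holomorphic coefficients.}
\end{equation}

The coordinate changes $x\mapsto x+\sum_{k\ge1}\alpha_kx^{1-k}$ act polynomially on the space $\A$ of skew $11\times11$ matrices. Let $R$ be the ring of invariants, graded by weight. An element of $R_k$ defines a rational section of $\psi^k$.

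For $k\ge2$, the change $x\mapsto x+\alpha x^{1-k}$ fixes the entries of weight less than $k$. It shifts those of weight $k$ by $\alpha(j-i)/2$. So the changes with $\alpha_1=0$ take each matrix to a unique one with zero first and last row. Denote its entries by $b_{ij}$, for $1\le i<j\le9$. They are polynomials on $\A$ of weight $i+j+1$. For $i+j\le7$, the linear part of $b_{ij}$ is $a_{ij}-\frac{j-i}{i+j}a_{0,i+j}$.

The translations of $x$ act on $\C[b_{ij}]$ through a derivation $\partial$ lowering the weight by one, and $R=\ker\partial$. We have $\partial b_{12}=0$ and $\partial b_{13}=3b_{12}$. Hence $b_{13}=0$ is a slice where $b_{12}\ne0$, and $R$ separates the orbits there.

We call the nine $b_{ij}$ with $i+j\le7$ \emph{low}. Their weights are $4,5,6,6,7,7,8,8,8$.

\begin{Lem}\label{rational}
Let $D_\Gamma$ be rational with $h^0(\vartheta_Y)=1$. Along a general transversal disc, and for a suitable coordinate $x$,
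\[
\ord_t a_{ij}\ge\nu_i+\nu_j,\qquad\text{where }\ \nu_i=\min\bigl((i+\tfrac12)l_1,\ \tfrac12l_2\bigr).
\]
In particular, a homogeneous polynomial of weight $k$ has order at least $\min(kl_1,m)$.
\end{Lem}
\begin{proof}
The family is obtained by plumbing $\P^1$ to a family of smooth curves along $(x-x_e)y_e=t^{l_e}$. We choose $x$ with $p=\infty$ and $x_1=0$. Normalise $s=s_i$ to vanish along a section through a general point $q\in Y$.

As all $\kappa_e$ are odd, on the planar part we can write $s=\phi\sqrt{dx}$, with
\[
\phi=f+\sum_e\sum_{a\ge0}\beta_{e,-a-1}(x-x_e)^{-a-1},\qquad f=x^i .
\]
Let $\sum_{n\in\Z}\beta_{e,n}(x-x_e)^n$ be the Laurent series of $\phi$ in the annulus $e$. There
\begin{equation}\label{neck}
s=\pm\sqrt{-1}\,\sum_n\beta_{e,n}\,t^{(n+\frac12)l_e}\,y_e^{-n-1}\sqrt{dy_e}.
\end{equation}
Let $\mu\in\frac12\Z$ be the order of $s$ along $Y$. Cauchy's estimates on $Y$ give $\ord\beta_{e,-a-1}\ge\mu+(a+\frac12)l_e$. They also give $\phi=f+O(|t|^\mu)$ away from the $x_e$. So for $n\ge0$ we have $\beta_{e,n}=f^{(n)}(x_e)/n!+O(|t|^\mu)$.

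The limit of $t^{-\mu}s$ is a non-zero meromorphic section of $\vartheta_Y$ vanishing at $q$. Since $h^0(\vartheta_Y)=1$, it has a pole at some $q_e$. By \eqref{neck},
\[
\mu\ge\nu(f):=\min_{e,\ n\ge0}\bigl(\ord f^{(n)}(x_e)+(n+\tfrac12)l_e\bigr).
\]
Finally, $a_{ij}=\sum\beta_{e,-a-1}(x^j)^{(a)}(x_e)/a!$ has order at least $\mu+\nu(x^j)$. It remains to note that $\nu(x^i)\ge\nu_i$.
\end{proof}

The next proof uses a first-order variational formula of the kind found in \cite{Fay}.

\begin{Lem}\label{indep}
The low $b_{ij}$ are algebraically independent functions of $(C,p,x)$.
\end{Lem}
\begin{proof}
Take twelve general points $x_e\in\C$, and twelve general points $q_e$ on a general elliptic curve $Y$. By \eqref{parity}, they define a point of a rational divisor of $\bP$, of type $(1^{12})$. Let $y$ be a flat coordinate on $Y$. Write the plumbing as $(x-x_e)(y-q_e)=-r_e^2t$, with $r_e\ne0$.

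By the previous proof, and for suitable signs of the $r_e$, the section $t^{-1/2}s_i$ tends to
\[
\Bigl(\sum_e r_ex_e^i\,\zeta(y-q_e)+\mathrm{const}\Bigr)\sqrt{dy},
\]
where $\zeta$ is the Weierstrass function. The residue theorem gives $\sum r_ex_e^i=0$ for $i\le10$. So the $x_e$ determine the $r_e$ up to a common factor. The constant terms at the $q_e$ give the leading terms of the $\beta_{e,-1}$, and we obtain
\[
a_{ij}=t\sum_{e\ne e'}r_er_{e'}\,x_e^ix_{e'}^j\,\zeta(q_e-q_{e'})+O(t^2).
\]

Let $V\subset\C^9$ be the Zariski closure of the set of values of the low $b_{ij}$. Its tangent cone at $0$ contains $\sum_{e<e'}r_er_{e'}\zeta(q_e-q_{e'})\,w(x_e,x_{e'})$, where
\[
w_{ij}(x,x')=x^ix'^j-x^jx'^i-\tfrac{j-i}{i+j}\bigl(x'^{\,i+j}-x^{i+j}\bigr).
\]
Let $q_{2k-1}\to q_{2k}$ for $k=1,\dots,6$, at arbitrary relative rates. This shows that the tangent cone contains the span of six general vectors $w(x,x')$. The polynomials $w_{ij}$ are linearly independent, so they parametrise a non-degenerate variety in $\P^8$. Its secant varieties grow in dimension by at least two until they fill $\P^8$. Hence $V=\C^9$.
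\end{proof}

\begin{Lem}\label{UF}
There are non-zero polynomials $U\in R_{10}$ and $F\in R_{12}$ in the low $b_{ij}$ that vanish along every elliptic divisor.
\end{Lem}
\begin{proof}
Let $D_\Gamma$ be elliptic. Then $Y$ has genus one and $\vartheta_Y$ is trivial, so $h^0(\vartheta_\Gamma)=0$ by \eqref{parity}. Normalise $s_i$ as in Lemma \ref{rational}. Let $\mu$ and $\mu'$ be its orders along $Y$ and $X_\Gamma$.

Its limit on $Y$ has a pole, so $\mu\ge\mu'+\frac12$ by \eqref{neck}. Again by \eqref{neck}, its limit on $X_\Gamma$ is then regular at the nodes. That limit must have a pole at $p$, which forces $\mu'=0$. Thus $(a_{ij})$ converges to the matrix defined in the same way by the even spin curve $(X_\Gamma,p,\vartheta_\Gamma)$.

Write this curve as $y^2=w(w^2+\alpha w+\beta)$, with $s_0^2=w\,dw/2y$, and take $x=y/w$. Then $x^2=w+\alpha+\beta/w$. The sections of $\vartheta_\Gamma$ with poles only at $p$ are spanned by the $w^ks_0$ and $xw^ks_0$. So the $a_{ij}$ are homogeneous polynomials in $\alpha$ and $\beta$, which have weights $2$ and $4$. For $\beta=0$, these sections lie in $\C[x]\sqrt{dx}$. Hence $\beta$ divides every $a_{ij}$ and every $b_{ij}$.

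The polynomials in the low $b_{ij}$ of weights $9,10,11,12$ form spaces of dimensions $1,3,4,9$. So the invariants of weights $10$ and $12$ have dimensions at least $2$ and $5$. They have no linear terms, and thus restrict to $\langle\alpha\beta^2\rangle$ and $\langle\alpha^2\beta^2,\beta^3\rangle$. Both restriction maps have a kernel.
\end{proof}

By Lemma \ref{indep}, neither $U$ nor $F$ vanishes identically on $\cP$.

Call a rational divisor \emph{special} if $h^0(\vartheta_Y)>1$. Then $h^0(\vartheta_Y)\ge3$ by \eqref{parity}, and $W'$ vanishes on it. Let $E$ be the sum of the rational divisors that are special or of type $(21,1)$. Put
\[
\textstyle\cL=\psi^2\otimes\cN(-2E),\qquad B=D_h+\sum c_\Gamma D_\Gamma+12E .
\]
Proposition \ref{canonical} now provides a non-zero map
\begin{equation}\label{key}
\cL^6\otimes\cN^6(B)\to K_{\bP}(D).
\end{equation}

\begin{Prop}\label{sections}
For $f\in R_{2k}$, the product $\tilde f=W'^kf$ is a regular section of $\cL^k$. We have $\dv\tilde F+B\ge D$. The coefficient $d_\Gamma$ of $D_\Gamma$ in $\dv\tilde U+B$ is at least $\max(c_\Gamma,0)$. It is positive unless $D_\Gamma$ is rational, non-special and of type $(19,1,1)$.
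\end{Prop}
\begin{proof}
The polynomial $f$ has degree at most $k$ in the $a_{ij}$. By \eqref{cramer} and Lemma \ref{minors}, $\tilde f$ is a regular section of $(\psi^2\otimes\cN)^k$, of order at least $2k$ along special divisors. For a non-special divisor of type $(21,1)$, the same bound follows from Lemma \ref{rational}, since there $\nu_i=i+\frac12$. This proves the first claim.

By Lemma \ref{numerics}, $B$ has positive coefficients on $E$, and on all divisors that are neither rational nor elliptic. Lemma \ref{UF} deals with the elliptic ones.

Consider a rational divisor not in $E$. Every monomial in $U$ or $F$ has at least two factors $b_{ij}$. By Lemma \ref{rational}, such a monomial of weight $k$ has order greater than $m$, or at least $kl_1$. Now apply Lemma \ref{numerics}(b).
\end{proof}

\begin{Cor}\label{form}
The space $\cP$ is not uniruled.
\end{Cor}
\begin{proof}
The image of $\tilde FW'^6$ under \eqref{key} is a non-zero holomorphic top form on $\bP$. It is square integrable, so it extends to every smooth projective model of the coarse space.
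\end{proof}

\subsection{Quotient singularities}
Pluricanonical forms do not extend automatically. We combine the Reid--Tai estimate, as used in \cite{HM,CCM}, with a congruence.

\begin{Thm}\label{technical}
Let $s\in H^0(\bP,\cL^{5k})$. The $10k$-canonical form obtained from $\tilde U^{11k}sW'^{60k}$ by \eqref{key} is regular on every smooth projective model of the coarse space of $\cP$.
\end{Thm}
\begin{proof}
Let $v$ be the valuation of a prime divisor on such a model. Near a general point of the divisor, extract a root of its equation. The map to $\bP$ then lifts to a chart, centred at a point with curve $(X,p)$. The deck transformation acts through an element $\gamma$ of the stabiliser. Thus $v$ extends to functions on the chart, with rational values. If $\gamma^*y=e^{2\pi i\theta}y$, then $v(y)\equiv\theta \bmod\Z$.

Let $\mathbf e$ be a local generator of $\cL$, and let $\sigma$ be the image of $\tilde U\mathbf eW'^6$ under \eqref{key}. Let $A$ be the order of $\sigma$ at $v$, measured against a logarithmic top form. It suffices to prove
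\[
A+\tfrac1{10}v(\tilde U)\ge1 .
\]
Complete the $t_i$ to a system of eigencoordinates, with eigenvalues $e^{2\pi i\theta}$ and $0\le\theta<1$. Let $\age$ be the sum of the $\theta$ over the coordinates other than the $t_i$. By Proposition \ref{sections},
\begin{equation}\label{RT}
A\ge\age+6v(W')+\sum d_{\Gamma_i}v(t_i),
\end{equation}
and all terms are non-negative.

The form $\sigma$ has at most a simple pole, along a smooth divisor. So $A>0$ unless $v$ is the valuation of a divisor of type $(19,1,1)$ with $d_\Gamma=0$. The general curve of that divisor has no automorphisms, and $t$ is the smoothing parameter of a node. Hence in that case $v(t)\ge1$ and $v(\tilde U)\ge10$, as required.

We may now assume $A>0$ and $\age<1$, and we show $A\ge1$.

\emph{Step 1: the order of $\gamma$.}
An orbit of $d$ horizontal nodes contributes at least $(d-1)/2$ to the age.

Suppose that $H_j$ has an eigenvalue of order $d\ge3$. Then it has all primitive $d$-th roots of unity as eigenvalues. They contribute a sum of fractional parts $\sum\{a/d-\theta\}$, where $\theta$ is given by the action on the differential of level $j$. This sum is at least $\frac13$ for $d=3,6$, and at least $\frac12$ for $d=4$. In these cases it equals $1$ if $\gamma$ multiplies the differential by $\pm1$.

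The sum exceeds $1$ for $d=5,8,10,12$, by inspection. For larger $\varphi(d)$ it is at least $2(\varphi(d)-1)/3\pi>1$. Indeed, the sum of the primitive roots has modulus at most one, and $1-\cos x\le\frac34x$ for $x\ge0$.

Let $M$ be the order of $\gamma$ on $X$. The group $\operatorname{Aut}(X,p)$ acts faithfully on $H^1(X)$ \cite[Theorem 1.13]{DM}. So Lemma \ref{rep} shows that $M$ divides $12$, and
\begin{equation}\label{order}
\age\ge\tfrac13\ \text{ if }3\mid M,\qquad \age\ge\tfrac12\ \text{ if }4\mid M,\qquad\age\ge\tfrac56\ \text{ if }M=12 .
\end{equation}
Functions on the deformation space of $(X,p)$ have valuations in $\frac1M\Z$. This applies to $W$, and to the smoothing parameter of a vertical node $e$. We denote the valuation of the latter by $v_e>0$.

\emph{Step 2: the case $v(W')>0$.}
We have
\[
v(W')=v(W)-\sum_in_{\Gamma_i}\ell_iv(t_i)-\sum_e\frac{\kappa_e^2-\varepsilon_e}8\,v_e .
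\]
Following a path in the dual graph between consecutive levels shows that $\ell_iv(t_i)$ is an integral combination of the $v_e$.

If all $\kappa_e$ are odd, it follows that $v(W')\ge1/M$. If some $\kappa_e$ is even, then $v(W')\ge1/(2M)$. In that case also $\sum d_{\Gamma_i}v(t_i)\ge v_e\ge1/M$, by Lemma \ref{numerics}(a). Either way $A\ge\age+4/M$, which is at least $1$ by \eqref{order}.

\emph{Step 3: the congruence when $v(W')=0$.}
Now $W'$ is a unit on the chart, so $\cL\cong\psi^2(-2E)$ and no special divisor is present. If $E$ does not pass through the centre, put $p^*=p$.

Otherwise, $E$ is the divisor of the lowest passage and has type $(21,1)$. The lowest component is rational with three special points, so $\gamma$ is trivial on it. Let $p^*$ be the upper branch of the node with $\kappa_e=21$. It lies on the next level. For if not, that level would have a single zero, of order $0$, and could not be connected to the levels above it. Thus $E$ is defined by the smoothing parameter of this node.

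In both cases, let $\rho$ be the eigenvalue of $\gamma$ on the cotangent line at $p^*$. We can choose $\mathbf e$ so that $\gamma^*\sigma=\rho^2\sigma$. Hence
\[
A\in\tfrac1r\Z,\qquad\text{where $r\in\{1,2,3,6\}$ is the order of $\rho^2$.}
\]
If $r=1$, we are done. So let $r>1$.

We claim that $X$ has a vertical node. Otherwise $X$ is irreducible, and $\gamma$ multiplies $\omega$ by $\rho^{23}$, which has order $M\ge3$. So $\gamma$ permutes the branches of the nodes freely, and it fixes no node. As $\age<1$, there are at most three nodes. Then $\widetilde X$ has genus at least $9$ and an automorphism of order $3$ or $4$. By the Riemann--Hurwitz formula, it has at least three pairs of non-real eigenvalues. This contradicts $\age<1$.

The lowest passage is not rational of type $(19,1,1)$, since that would give $\rho=\pm1$. So \eqref{RT} gives $A>\age$. For $r=2$ and $r=6$, \eqref{order} now gives $A>1-\frac1r$, and so $A\ge1$.

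\emph{Step 4: the case $r=3$.}
It suffices to show $A>\frac23$. Let $\tau=\gamma^{M/3}$. It fixes all horizontal nodes, because $\age<1$. If it has two pairs of non-trivial eigenvalues on $\bigoplus H_j$, then $A>\age\ge\frac23$. So assume that it has only one.

By Lemma \ref{rep}, $\tau$ then acts trivially on $H_1(G)$ and preserves every component of positive genus. It also preserves the component of $p$. So it fixes a vertex and all leaves of $G$, and therefore acts trivially on $G$.

Let $X^*$ be the normalised component containing $p^*$. On it, $\tau$ is non-trivial and fixes all special points, so $X^*$ has positive genus. There is only one pair of non-trivial eigenvalues. By the Riemann--Hurwitz formula, $X^*$ is elliptic with at most three special points.

If $p^*\ne p$, then $\gamma$ multiplies the differential on $X^*$ by $\rho^{21}=\pm1$. This gives $\age\ge1$, a contradiction. So $p^*=p$. Then $X^*$ has at most two poles, of total order $22$, and one of its nodes has $\kappa_e\ge10$. All passages have $g_{\Gamma_i}\ge1$, so \eqref{c} gives
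\[
\sum d_{\Gamma_i}v(t_i)\ge\frac{\kappa_e-1}2\,v_e\ge\frac9{24}.
\]
Therefore $A\ge\frac13+\frac38>\frac23$.
\end{proof}

\section{Conclusion}

It remains to find enough sections of $\cL$.

\begin{Prop}\label{big}
The line bundle $\cL$ is big.
\end{Prop}
\begin{proof}
Let $(C,p)\in\cP$ be general. By Corollary \ref{form} and Proposition \ref{pencil}, $C$ is not extendable. So its Wahl map is surjective, by Theorem \ref{known}. As $\vartheta(11p)\cong K_C$, this means that the sections $r\,ds-s\,dr$, for $r,s\in H^0(\vartheta(11p))$, span $H^0(K_C^2(22p))$.

Let $\widehat\cP$ parametrise the points of $\cP$ with $W\ne0$, together with a coordinate $z$ modulo $z^{22}$. It has dimension $44$. We claim that the map $(a_{ij})\colon\widehat\cP\to\A$ is an immersion at a general point.

A tangent vector is a class in $H^1(T_C(-22p))$, represented by a meromorphic vector field $\xi$ near $p$. The expansion of a section $s\in H^0(\vartheta(11p))$ varies by
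\[
\dot s=L_\xi s+s',\qquad s'\in H^0(C\setminus p,\vartheta),
\]
where $L_\xi$ is the Lie derivative.

Suppose that the $a_{ij}$ are constant to first order. Then $\dot s_i=O(x^{-12})\sqrt{dx}$. The same holds for $\sqrt\omega$, since we stay in the stratum. These twelve sections form a basis. For any two of them $\Res_p(r\dot s)=0$, while $\Res_p(rs')=0$ by the residue theorem. Hence
\[
0=\Res_p(rL_\xi s)=\tfrac12\Res_p\xi\,(r\,ds-s\,dr).
\]
By Serre duality the class of $\xi$ vanishes, which proves the claim.

The coordinate changes act on $\A$ through a group of dimension $20$. The function $b_{12}$ is non-zero on $\widehat\cP$, by Lemma \ref{indep}. So $R$ separates the general orbits in the image. It therefore contains $24$ homogeneous elements that are algebraically independent on $\widehat\cP$. After raising them to powers, they have the same even weight. By Proposition \ref{sections}, they give $24$ algebraically independent sections of a power of $\cL$.
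\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $g\le11$, apply Lemma \ref{extend} and Proposition \ref{pencil}.

For $g=12$, Theorem \ref{technical} embeds $H^0(\cL^{5k})$ into the space of $10k$-canonical forms on a smooth projective model. By Proposition \ref{big}, that model is of general type.

For $g\ge13$, the space $\cP_g^-$ is of general type by \cite{CCM}.
\end{proof}

\section{Generalisation}

We finish with the strata that have several zeros.

\begin{proof}[Proof of Theorem \ref{main2}]
The hyperelliptic components are dominated by spaces of points on $\P^1$, so they are unirational. Lemma \ref{extend} and Proposition \ref{pencil} cover the other components, except when $g=10$ and $n\ge2$.

In that case, form $X$ by gluing $p_1$ to $p_2$. It is extendable by Lemma \ref{extend}. In \eqref{local} we can take $f=xy$ and $\phi=x^{m_1+1}+y^{m_2+1}$. So $X_s$ has a node at $o$ for small $s$.

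The orders of $u'$ on the two branches are upper semicontinuous in $s$. Their sum is the length of the base scheme at $o$. Hence both are constant, and $\omega_s$ has zeros of orders $m_1$ and $m_2$ there. The other zeros are smooth base points.

The tangent cones of the $X_s$ at $o$ are the conics $xy+c(s)Q(x,y)=0$. Here $Q$ is the quadratic part of $\phi$, and $c(s)=sk(0)/(1-sk'(0))$. Choosing a branch thus defines a cover of the $s$-line whose components are rational. We obtain a rational curve in $\cP_{10}(\mu)$ through the given general point. It is non-constant by Lemma \ref{noniso}.
\end{proof}

\end{document}
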